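\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Blow-up for defocusing fractional NLS]{On Blow-up for the Defocusing Cubic Fractional Schr\"odinger Equation in the Plane}
\author{Claude}
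\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\sigma\in(0,\frac12)$. We prove that the defocusing equation
$$i\partial_tu+(-\Delta)^\sigma u+|u|^2u=0\quad\text{in }\R^2$$
has solutions which start from smooth compactly supported data and blow up in finite time. This is the whole energy-supercritical range: for $\sigma>\frac12$, smooth solutions are global. The singularity is self-similar. Its profile is a thin rotating ring, which is driven to the origin by the recoil of its own radiation.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\sigma\in(0,1)$. This paper is about large solutions of the defocusing cubic fractional Schr\"odinger equation
\begin{equation}\tag{$\textup{NLS}_\sigma$}
i\partial_tu+(-\Delta)^\sigma u+|u|^2u=0,\quad u(0,y)=u_0(y),\quad y\in\R^2.
\end{equation}
Such equations occur in fractional quantum mechanics \cite{Las} and, with $\sigma<\frac12$, as models of wave turbulence \cite{MMT}. The flow conserves two positive quantities,
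\begin{align*}
M[u]&=\int|u|^2\,dy&&\textup{(mass)},\\
E[u]&=\int\tfrac12\big||\nabla|^\sigma u\big|^2+\tfrac14|u|^4\,dy&&\textup{(energy)}.
\end{align*}
The scaling $u\mapsto\varrho^\sigma u(\varrho^{2\sigma}t,\varrho y)$ preserves the equation and the $\dot H^{s_c}$ norm, where
$$s_c=1-\sigma.$$
Thus the problem is energy-supercritical exactly when $\sigma<\frac12$.

Hong and Sire \cite{HS} proved local well-posedness in $H^s$ for $s>s_c$ and $\sigma\ne\frac12$, and they set aside the questions of large data and blow-up. For $\sigma>\frac12$ their theorem gives global solutions; see \cite{Wang} for data below the energy space, and \cite{GSWZ} for the radial energy-critical problem. Blow-up has been studied for the focusing sign, see for instance \cite{BHL}.

For defocusing supercritical equations, the known singularities concern local dispersion. Tao \cite{Tao} constructed them for specially designed systems. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} obtained them for the scalar equation with $\sigma=1$, when the dimension and the power are $(5,9)$, $(6,5)$, $(8,3)$ or $(9,3)$. Recent work gives stable blow-up on $\mathbb T^{12}$ for a large power \cite{OAI}, and blow-up in dimensions three, four and five \cite{BCGS}. For wave equations we refer to \cite{SWZ,CIP}. We know of no earlier result for the defocusing equation with $\sigma<\frac12$.

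\subsection*{Main results}
We show that global regularity for $(\textup{NLS}_\sigma)$ fails as soon as the energy is supercritical. The first step is an exact self-similar solution.

\begin{theorem}[Self-similar solutions]\label{profile}
Let $\sigma\in(0,\frac12)$. For every sufficiently large integer $m$, there exist $\varpi\in\R$ and a nonzero function $U=f(|y|)e^{im\arg y}\in C^\infty(\R^2)$, with $|\partial^\alpha U(y)|\le C_\alpha\la y\ra^{-\sigma-|\alpha|}$ for all $\alpha$, such that
$$(1-t)^{-\frac12-i\varpi}\,U\big((1-t)^{-\frac1{2\sigma}}y\big)$$
solves $(\textup{NLS}_\sigma)$ for $t<1$.
\end{theorem}

The same singularity can be reached from localized data.

\begin{theorem}[Finite time blow-up]\label{blowup}
Let $\sigma\in(0,\frac12)$, and let $U,\varpi$ be as in Theorem \ref{profile}. There exists $u_0\in C_c^\infty(\R^2)$ whose solution belongs to $C([0,1);H^s)$ for all $s$ and satisfies, for some $\delta>0$,
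$$\Big\|(1-t)^{\frac12+i\varpi}u\big(t,(1-t)^{\frac1{2\sigma}}\,\cdot\,\big)-U\Big\|_{L^\infty}\lesssim(1-t)^\delta.$$
In particular, $\|u(t)\|_{L^\infty}\sim(1-t)^{-1/2}$ as $t\to1$.
\end{theorem}

Together with \cite{HS}, this settles global regularity for all the exponents considered there.

\begin{corollary}[Sharp threshold]\label{dichotomy}
Let $\sigma\in(0,1)$ with $\sigma\ne\frac12$. All data in $\bigcap_sH^s(\R^2)$ give global smooth solutions of $(\textup{NLS}_\sigma)$ if and only if $\sigma>\frac12$.
\end{corollary}

\begin{remark}
By scaling, the mass and the energy in Theorem \ref{blowup} can be made arbitrarily small. The proof gives a manifold of blow-up data of finite codimension. We do not prove full stability, and we do not treat the critical value $\sigma=\frac12$, other powers, or $\R^d$ with $d\neq 2$.
\end{remark}

Let us describe the mechanism. Near the circle $|y|=m$, a wave with angular momentum $m$ has the radial dispersion relation
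$$a(\xi)=(1+\xi^2)^\sigma.$$
If $\sigma<\frac12$, then $a$ is concave for large $\xi$. A wave packet at such a frequency $\xi_0$ obeys a \emph{focusing} cubic equation, and it forms a soliton of small amplitude $\e$. The tangent to the graph of $a$ at $\xi_0$ meets the graph again, at a frequency $k$, so the soliton radiates. The radiation carries a fraction $a(k)/a(\xi_0)$ of the soliton's energy per unit mass. In a self-similar collapse at scale $\varrho$, the mass and the energy of the ring behave like $\varrho^{2s_c}$ and $\varrho^{2s_c-2\sigma}$. This requires
\begin{equation}\label{ratio}
\frac{a(k)}{a(\xi_0)}=\frac{s_c-\sigma}{s_c}=\frac{1-2\sigma}{1-\sigma}.
\end{equation}
Because the ring rotates, $\xi_0$ is a free parameter, and \eqref{ratio} has a solution for every $\sigma<\frac12$. We then choose $\e$ so that the rate of radiation matches the rate of collapse. For this we must prove that the radiation, which is smaller than any power of $\e$, is not zero.

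Several ideas come from earlier work. Radiating solitons of the one-dimensional defocusing model, and their drift to high frequencies, were found formally and numerically in \cite{ZGPD,RNZ}. A balance between collapse and exponentially small radiation also underlies the focusing profiles of \cite{BMR}, and collapsing rings for the focusing equation appear in \cite{MRS}. Section \ref{s:no} adapts the formal Fourier method of Akylas and Yang \cite{AY}; a rigorous nonexistence theorem of this kind for a fourth order ODE is in \cite{AM}. The passage from a profile to localized data by a stable manifold is a familiar step, see \cite{MRRS,DS}.

From now on $\sigma\in(0,\frac12)$ is fixed. We write $D=-i\partial_x$ and $\la f,g\ra=\int f\bar g$, and $\check g$ is the convolution kernel of $g(D)$.

\section{Reduction to One Dimension}

\subsection{Similarity variables}
For $\lambda\in\R$ and $b>0$, put
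\begin{equation}\label{simvar}
1-2\sigma bt=e^{-2\sigma b\tau},\qquad u(t,y)=e^{(b\sigma+i\lambda)\tau}V(\tau,e^{b\tau}y).
\end{equation}
Then $(\textup{NLS}_\sigma)$ becomes
\begin{equation}\label{flow}
\partial_\tau V=-i\cA V+i|V|^2V,\qquad\cA=\lambda-ib(y\cdot\nabla+\sigma)-(-\Delta)^\sigma,
\end{equation}
and the linear flow is
\begin{equation}\label{group}
S(\tau)f=e^{-(b\sigma+i\lambda)\tau}\big(e^{it(-\Delta)^\sigma}f\big)(e^{-b\tau}\,\cdot\,).
\end{equation}
We look for a solution of $\cA U=|U|^2U$. A final rescaling makes $2\sigma b=1$ and gives the form in Theorem \ref{profile}.

Let $h=1/m$ and $b=vh$, where $v>0$. Write $|y|=me^{hx}$ and
$$\cJ W(y)=e^{-\sigma hx}W(x)e^{im\arg y},\qquad c(x)=e^{-2\sigma hx}.$$
For $0<\re\gamma<2$, the Fourier transform of $|y|^{-\gamma}e^{im\arg y}$ is
$$2\pi(-i)^m2^{1-\gamma}\frac{\Gamma(1+\frac{m-\gamma}2)}{\Gamma(\frac{m+\gamma}2)}|\eta|^{\gamma-2}e^{im\arg\eta}.$$
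We use this with $\gamma=\sigma-im\xi$ and $\gamma=3\sigma-im\xi$, and superpose in $\xi$. For $W\in C_c^\infty(\R)$ we get $(-\Delta)^\sigma\cJ W=\cJ(c\,a_h(D)W)$, where
$$a_h(\xi)=(2h)^{2\sigma}\frac{\Gamma(z_++\frac{3\sigma}2)\,\Gamma(z_-+1-\frac\sigma2)}{\Gamma(z_++\frac\sigma2)\,\Gamma(z_-+1-\frac{3\sigma}2)},\qquad z_\pm=\frac{1\mp i\xi}{2h}.$$
Hence $\cA\cJ=\cJ P$, and the profile equation takes the form
\begin{equation}\label{1d}
PW=c|W|^2W,\qquad P=\Lambda-c\,a_h(D),\qquad\Lambda=\lambda+vD.
\end{equation}

\begin{lemma}[Symbol]\label{symbol}
On $\Omega=\{|\im\xi|\le\frac12+|\re\xi|\}$, we have $a_h=a+h\beta_h$, where $\beta_h$ is analytic and
$$\beta_h=-i(1-2\sigma)a'+O(h\la\xi\ra^{2\sigma-2}).$$
\end{lemma}

\begin{proof}
On $\Omega$, $|\arg z_\pm|\le\frac{3\pi}4$ and $|z_\pm|\sim\la\xi\ra/h$. Stirling's formula gives
$$\frac{\Gamma(z+s)}{\Gamma(z+s')}=z^{s-s'}\Big(1+\frac{(s-s')(s+s'-1)}{2z}+O(|z|^{-2})\Big).$$
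The two first order terms add up to $\sigma(1-2\sigma)h(\frac1{1+i\xi}-\frac1{1-i\xi})$, which equals $-ih(1-2\sigma)a'/a$.
\end{proof}

We often move the contour of a Fourier integral to $\partial\Omega$. This shows that an analytic symbol which is $O(\la\xi\ra^{2\sigma-1})$ on $\Omega$ has a kernel bounded by a multiple of
$$K(x)=|x|^{-2\sigma}e^{-|x|/2}.$$
In particular, $|\check\beta_h|+|x\check a|\lesssim K$, and $a_h(D)$ maps bounded Lipschitz functions to bounded functions. Similarly, all derivatives of $\check a_h$ are $O(e^{-|x|/2})$ for $|x|\ge1$.

As $a_h(D)$ has order less than one, the usual bootstrap gives the following \emph{interior regularity}. Suppose that $\Lambda W=c_1(a_h(D)W+|W|^2W)+f$ near $x$, where $W$ is bounded and $c_1$ has bounded derivatives. If $f$ is bounded in $H^n$ near $x$, then
\begin{multline}\label{interior}
\|W\|_{H^{n+1}(x-1,x+1)}+\|a_h(D)W\|_{H^n(x-1,x+1)}\\
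\lesssim\|f\|_{H^n(x-2,x+2)}+\sup_ze^{-|z|/3}|W(x+z)|.
\end{multline}
The same estimate holds for the difference of two such solutions.

Next, we invert $P$ crudely in the space $\cH$ with norm
$$\|W\|_\cH=\|e^{-(1+\sigma)hx}W\|_{H^2(\R)}.$$

\begin{lemma}[Global inverse]\label{global}
$P$ has a linear right inverse $P^{-1}:\cH\to\cH$ of norm $O(1/b)$.
\end{lemma}

\begin{proof}
We have $\Delta\cJ W=e^{-(2+\sigma)hx}e^{im\arg y}\mathcal DW$ with $\mathcal D=(\partial_x-\sigma h)^2-1$. So $h^{1/2}\Delta\cJ$ is an isomorphism, with uniform bounds, from $\cH$ onto the subspace of $L^2(\R^2)$ with angular momentum $m$. By \eqref{group}, $e^{-2b\tau}S(\tau)$ acts on this subspace with norm $e^{-b(1+\sigma)\tau}$. Given $f\in\cH$, define $W$ by
$$\Delta\cJ W=i\int_0^\infty e^{-2b\tau}S(\tau)\Delta\cJ f\,d\tau.$$
Then $\|W\|_\cH\lesssim b^{-1}\|f\|_\cH$ and $(\cA-2ib)\Delta\cJ W=\Delta\cJ f$. Since $(\cA-2ib)\Delta=\Delta\cA$, approximation of $W$ by test functions gives $\mathcal D(PW-f)=0$. The kernel of $\mathcal D$ is spanned by $e^{(\sigma h\pm1)x}$, whereas $e^{-2h|x|}(PW-f)\in L^2$. Thus $PW=f$.
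\end{proof}

\subsection{Choice of parameters}
We have $a''<0$ on $(\xi_*,\infty)$, where $\xi_*=(1-2\sigma)^{-1/2}$. For $\xi_0>\xi_*$ and $\e\ge0$, we choose
$$v=a'(\xi_0),\qquad A=-\tfrac12a''(\xi_0),\qquad\lambda=a(\xi_0)-v\xi_0+A\e^2,$$
and we set $\ell(\xi)=\lambda+v\xi-a(\xi)$. Then $\ell(\xi_0+s)=A(\e^2+s^2)+O(|s|^3)$.

\begin{lemma}[Resonance]\label{geometry}
Let $\e=0$. Besides $\xi_0$, the function $\ell$ has exactly one real zero $k$. It satisfies $k<\xi_0$, and $\ell'>0$ on $(-\infty,k]$. The quantity
$$\mathcal B(\xi_0)=(1-2\sigma)a(\xi_0)-(1-\sigma)a(k)$$
is negative for $\xi_0$ close to $\xi_*$ and positive for large $\xi_0$.
\end{lemma}

\begin{proof}
The function $a'$ is negative on $(-\infty,0)$, increases on $(0,\xi_*)$, and then decreases to zero. So $\ell$ increases from $-\infty$ to a positive maximum, decreases to $\ell(\xi_0)=0$, and increases again. This gives the first claims. As $\xi_0\to\xi_*$, we have $k\to\xi_*$ and $\mathcal B\to-\sigma a(\xi_*)$. As $\xi_0\to\infty$, we have $\lambda=(1-2\sigma+o(1))a(\xi_0)>1$. Then $\ell(0)>0$, so $k<0$ and $a(k)=\lambda+vk<\lambda$. Hence $\mathcal B\ge(\sigma(1-2\sigma)+o(1))a(\xi_0)$.
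\end{proof}

We fix $J=[\xi_-,\xi_+]\subset(\xi_*,\infty)$ with $\mathcal B(\xi_-)<0<\mathcal B(\xi_+)$. In Sections \ref{s:lin}--\ref{s:no} we assume
$$\xi_0\in J,\qquad0<\e\le\e_0,\qquad0<h\le\e^4.$$
Implicit constants depend only on $\sigma$ and $J$, and $o(1)$ tends to zero with $\e_0$, uniformly in the other parameters. We keep the name $k$ for the only real zero of $\ell$, and we write
$$L=\log(1/\e),\qquad Y=h^{-1/3}.$$
Since $\e Y\ge h^{-1/12}$, the number $e^{-\e Y}$ is smaller than any power of $h$.

\section{Linear Estimates}\label{s:lin}

The operator $P$ has turning points far to the left of the origin. We remove them for the moment. Fix a smooth $\varphi$ with $0\le\varphi'\le1$, such that $\varphi(t)=t$ for $t\ge-1$ and $\varphi$ is constant for $t\le-2$. Let
$$\tilde c(x)=c(Y\varphi(x/Y)),\qquad\tilde P=\Lambda-\tilde c\,a_h(D).$$
Then $\tilde c=c$ for $x\ge-Y$, $0<\tilde c\le1+\e^{5/2}$, and
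\begin{equation}\label{slow}
|\tilde c(x')-\tilde c(x)|\le h\tilde c(x)|x-x'|e^{h|x-x'|}.
\end{equation}
By Lemma \ref{geometry}, the frozen symbol $p_x(\xi)=\lambda+v\xi-\tilde c(x)a(\xi)$ has exactly one real zero $k_x$. This zero depends smoothly on $\tilde c(x)$ and stays away from $\xi_0$, and $r_x=1/p_x'(k_x)\sim1$. Note that $p_0=\ell$ and $k_0=k$. We define
$$g_x(\xi)=\frac1{p_x(\xi)}-\frac{r_x}{\xi-k_x},\qquad G(z)=\frac{e^{-\e|z|+i\xi_0z}}{2A\e}.$$
Thus $G$ is the kernel of $[A(\e^2+(D-\xi_0)^2)]^{-1}$. For $n\geq1$, let $K_n(z)=(n+|z|^{-2\sigma})e^{-3\e|z|/4}$.

\begin{lemma}[Kernel bounds]\label{kernels}
The kernels of $g_x$ and $ag_x$ are $O(K_{1/\e})$. The kernel of $(\xi-\xi_0)g_x$ is a bounded multiple of the Dirac mass plus $O(K_L)$. Moreover,
$$|\check g_x-G|\lesssim K_{L+|1-\tilde c(x)|\e^{-3}}.$$
\end{lemma}

\begin{proof}
Consider the region $|\im\xi|\le\frac34\e+(|\re\xi|-C_1)_+$, with $C_1$ large. Put $s=\xi-\xi_0$. For small $s$ in this region,
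$$p_x=A(\e^2+s^2)+(1-\tilde c(x))a+O(|s|^3),\qquad\re p_x\gtrsim(\e+|s|)^2.$$
Away from $\xi_0$ and $k_x$, we have $|p_x|\gtrsim\la\xi\ra$. So $g_x$ is analytic in the region. For $|s|\le1$,
\begin{gather*}
|g_x|\lesssim(\e+|s|)^{-2},\\
\Big|g_x-\frac1{A(\e^2+s^2)}\Big|\lesssim\frac1{\e+|s|}+\frac{|1-\tilde c(x)|}{(\e+|s|)^4}.
\end{gather*}
For $|s|\ge1$, we have $sg_x=v^{-1}-r_x+O(|s|^{2\sigma-1})$. It remains to move the contour to the boundary of the region.
\end{proof}

Let $\Phi(x)=\int_0^xk_{x'}dx'$. Our parametrix is $Bf=\rho+\phi$, where
\begin{equation}\label{param}
\begin{aligned}
\rho(x)&=i\int_{-\infty}^xe^{i\Phi(x)-i\Phi(x')}r_{x'}f(x')\,dx',\\
\phi(x)&=\int\check g_{x'}(x-x')f(x')\,dx'.
\end{aligned}
\end{equation}
The part $\rho$ is the outgoing radiation. We measure solutions and sources with the weights
$$\omega(x)=\min(1,e^{\e x/2}),\qquad\nu(x)=\e^2e^{-\e|x|/2}+hc(x)\one_{x>0},$$
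and we write $\|f\|_\omega=\|f/\omega\|_{L^\infty}$ and $\|f\|_\nu=\|f/\nu\|_{L^\infty}$. Both weights change by at most a factor $Ce^{\e|z|/2}$ under translation by $z$.

\begin{proposition}[Outgoing inverse]\label{outgoing}
We have $\tilde PB=I+\cE$, where
\begin{equation}\label{error}
|\cE f|\lesssim h\tilde c\,\big(K^\sharp*|\rho|+K_{1/\e}^\sharp*|f|\big)
\end{equation}
and $\sharp$ denotes multiplication by $(1+|z|)e^{h|z|}$. The operator $I+\cE$ has a uniformly bounded inverse in the norm $\|\cdot\|_\nu$. Hence $T=B(I+\cE)^{-1}$ is a right inverse of $\tilde P$, and $\|Tf\|_\omega\lesssim\|f\|_\nu$. If $|f|\le\e^2e^{-2\e|x|}$, then
\begin{equation}\label{core}
\|\cE f\|_\nu\lesssim\e,\qquad|\phi-G*f|\lesssim\e Le^{-\e|x|/2},\qquad\|Tf-G*f\|_\omega\lesssim\e L.
\end{equation}
\end{proposition}

\begin{proof}
Let $d_x(\xi)=p_x(\xi)/(\xi-k_x)$. Its kernel is $v$ times the Dirac mass plus $O(K)$, and $|\check d_x-\check d_{x'}|\lesssim|\tilde c(x)-\tilde c(x')|K$. Since $D\rho=k_x\rho+r_xf$, we obtain from \eqref{slow}
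$$[p_x(D)\rho](x)=\int\check d_x(x-x')r_{x'}f(x')\,dx'+O(h\tilde c\,K^\sharp*|\rho|).$$
On the other hand, $p_xg_{x'}=1-r_{x'}d_{x'}+(\tilde c(x')-\tilde c(x))ag_{x'}$. Therefore,
$$[p_x(D)\phi](x)=f(x)-\int\check d_{x'}(x-x')r_{x'}f(x')\,dx'+O(h\tilde c\,K_{1/\e}^\sharp*|f|).$$
We add the two identities. The remaining term $h\tilde c\beta_h(D)Bf$ obeys the same bounds, because $K*K_{1/\e}\lesssim K_{1/\e}$. This proves \eqref{error}.

If $|f|\le\nu$, then $|\rho|\lesssim\int_{-\infty}^x\nu\lesssim\omega$ and $|\phi|\lesssim\e^{-2}\nu\lesssim\omega$. The second term in \eqref{error} is $O(h\e^{-3}\nu)=O(\e\nu)$. The first term is of Volterra type. To make it small, we use the equivalent weight
$$\nu_n=\e^2e^{-\e|x|/2}+hc\,e^{n(1-c)}\one_{x>0}.$$
If $|f|\le\nu_n$, then $|\rho|\lesssim\e\omega+n^{-1}(e^{n(1-c)}-1)\one_{x>0}$, and the last function has Lipschitz constant at most $C_nh$. Hence $|\cE f|\le(C/n+C_n\e)\nu_n$. We fix $n$ large, and then take $\e_0$ small.

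Finally, let $|f|\le\e^2e^{-2\e|x|}$. Then $|\rho|\lesssim\e\omega$, which gives the first bound in \eqref{core}. The second follows from Lemma \ref{kernels}, as $|1-\tilde c(x)|\e^{-3}\lesssim\e|x|$. The third follows from these.
\end{proof}

We now introduce the soliton
$$Q(x)=\sqrt{2A}\,\e\sech(\e x)e^{i\xi_0x},\qquad M=\|Q\|_{L^2}^2=4A\e,$$
which satisfies $Q=G*(|Q|^2Q)$. Define
\begin{gather*}
\cV w=2|Q|^2w+Q^2\bar w,\qquad\cK w=G*\cV w,\\
\zeta_1=iQ,\qquad\zeta_2=\e^{-1}(\partial_x-i\xi_0)Q,\qquad Z_j=\cV\zeta_j.
\end{gather*}
Then $Z_1=|Q|^2\zeta_1$, $Z_2=3|Q|^2\zeta_2$ and $G*Z_j=\zeta_j$. It is classical that every bounded solution of $w=\cK w$ is a real combination of $\zeta_1$ and $\zeta_2$; see \cite{Wei}.

\begin{lemma}[Nondegeneracy]\label{nondeg}
If $\|f\|_\omega<\infty$, there is a unique pair $(w,\mu)$, with $\|w\|_\omega<\infty$ and $\mu\in\R^2$, such that
$$w-\cK w-\mu\cdot\zeta=f,\qquad\re\la w,Z_1\ra=\re\la w,Z_2\ra=0.$$
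It satisfies $\|w\|_\omega+\e|\mu|\lesssim\|f\|_\omega$.
\end{lemma}

\begin{proof}
Scaling and removing the phase reduce the problem to $\e=A=1$ and $\xi_0=0$. Since $\cK$ is compact, the system is Fredholm of index zero. Let $f=0$. The matrix $\re\la\zeta_i,Z_j\ra$ is diagonal and positive, and $\re\la w-\cK w,Z_j\ra=0$. So $\mu=0$, and then $w=0$.
\end{proof}

\section{Radiating Solitons}\label{s:rad}

We solve \eqref{1d} up to two Lagrange multipliers. For some parameters the radiation is too strong to be perturbative, so we truncate the nonlinearity. Fix a smooth nondecreasing $\Theta$ with $\Theta(t)=t$ on $[0,1]$, constant on $[2,\infty)$. Let $C_0=1+32\max_JA$, and set
$$\cN(W)=\theta\,\Theta(|W|^2/\theta)W,\qquad\theta(x)=\e^{1/2}h+C_0\e^2e^{-\e x}.$$
Then $\theta\ge4|Q|^2$, and $\cN(W)=|W|^2W$ wherever $|W|^2\le\theta$.

\begin{proposition}[Radiating soliton]\label{construction}
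There exist a function $W$, a vector $\mu\in\R^2$ and a number $R\in\mathbb C$ such that
\begin{equation}\label{modified}
PW=c\,\cN(W)+\mu\cdot Z,
\end{equation}
with the following properties.
\begin{enumerate}
\item[(i)] $|W|+|DW|\lesssim\e$, $\re\la W-Q,Z_j\ra=O(h)$, and $e^{-(1+\sigma)hx}W\in H^2(-\infty,-Y)$.
\item[(ii)] For $|x|\le3Y$ and $j=0,1$,
$$\big|D^jW-\xi_0^jQ-k^j\one_{x>0}Re^{i\Phi}\big|\lesssim\e^2Le^{-\e|x|/2}+h^{2/3}.$$
\item[(iii)] $|R|\lesssim\e^3L$, and $|W|\lesssim|R|+h^{2/3}$ for $|x|\ge3Y$.
\item[(iv)] For fixed $h$, both $\mu$ and $W$ (locally uniformly in $x$) depend continuously on $(\e,\xi_0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi_-$ be a smooth cutoff, equal to $1$ for $x\le-\frac Y2-1$ and to $0$ for $x\ge-\frac Y2$. Let $\chi_1=\chi_-(\cdot-1)$. We seek $W=W_1+\chi_-W_2$, with $W_1=Q+w$ and $\re\la w,Z_j\ra=0$, solving
\begin{align}
W_1&=T\big(\tilde c\,\cN(W_1)+\mu\cdot Z+f_2\big),\qquad f_2=-[P,\chi_-]W_2,\label{inner}\\
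W_2&=P^{-1}\big((c-\tilde c)(a_h(D)W_1+|W_1|^2W_1)+c\chi_1\mathcal M\big).\label{outer}
\end{align}
Here
$$\mathcal M=2|W_1|^2W_2+W_1^2\bar W_2+\chi_-(2|W_2|^2W_1+W_2^2\bar W_1)+\chi_-^2|W_2|^2W_2,$$
so that $\chi_-\mathcal M=|W|^2W-|W_1|^2W_1$. We work in the balls
$$\|w\|_\omega+\e|\mu|\le\e^{5/3},\qquad\|W_2\|_\cH\le e^{-\e Y/3}.$$
In these balls the truncation is inactive for $x<0$. Thus \eqref{inner} and \eqref{outer} imply \eqref{modified}.

\emph{Step 1: the equation for $W_1$.} Fix $W_2$. The decay of $\check a_h$ gives
\begin{equation}\label{comm}
\|f_2\|_{H^2(x-1,x+1)}\lesssim e^{-|x+Y/2|/3}\|W_2\|_\cH,\qquad\|f_2\|_\nu\lesssim\e^{-2}e^{\e Y/4}\|W_2\|_\cH.
\end{equation}
In particular, $\|f_2\|_\nu\le h^{10}$. With $\mathcal R(w)=\tilde c\,\cN(Q+w)-|Q|^2Q-\cV w$, equation \eqref{inner} reads
$$w-\cK w-\mu\cdot\zeta=(T-G*)\big(|Q|^2Q+\cV w+\mu\cdot Z\big)+T\big(\mathcal R(w)+f_2\big).$$
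We have $\|\mathcal R(0)\|_\nu\lesssim\e^4$. By considering separately the cases $|Q+w|^2\le\theta$ and $|Q+w|^2>\theta$, we see that the derivative of $\mathcal R$ in $w$ is bounded pointwise by a multiple of
$$|\tilde c-1||Q|^2+\tilde c\big(|Q||w|+\min(|w|^2,\theta)\big).$$
For $x>0$, we have $\min(|w|^2,\theta)\lesssim\e^{1/2}h+\e|w|e^{-\e x/2}$. It follows that
$$\|\mathcal R(w)-\mathcal R(w')\|_\nu\lesssim\e^{1/2}\|w-w'\|_\omega.$$
By Proposition \ref{outgoing} and Lemma \ref{nondeg}, the contraction principle gives a unique solution, and
\begin{equation}\label{wbound}
\|w\|_\omega+\e|\mu|\lesssim\e^2L.
\end{equation}
The solution is Lipschitz in $f_2$ for the norm $\|\cdot\|_\nu$.

\emph{Step 2: the equation for $W_2$.} By \eqref{interior} and \eqref{comm}, for $x\le-Y/4$,
$$\|W_1\|_{H^3(x-1,x+1)}+\|a_h(D)W_1\|_{H^2(x-1,x+1)}\lesssim e^{\e x/2}.$$
For two choices $W_2$ and $W_2'$, the difference obeys this bound with an extra factor $\e^{-2}e^{\e Y/4}\|W_2-W_2'\|_\cH$. Now $c-\tilde c$ is supported in $x\le-Y$. So the first term in \eqref{outer} contributes $O(h^{-C}e^{-\e Y/2})$ in $\cH$, with Lipschitz constant $O(h^{-C}e^{-\e Y/4})$.

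In the term $c\chi_1\mathcal M$, the growth of $c$ is absorbed by the decay of two of the three factors. This term contributes $O(h^{-C}e^{-\e Y/2}\|W_2\|_\cH)$, and its Lipschitz constant is also $O(h^{-C}e^{-\e Y/4})$. Hence \eqref{outer} has a unique solution in its ball.

\emph{Step 3: pointwise bounds.} The part $\chi_-W_2$ is $O(h^{10})$ in $C^1$, so it suffices to describe $W_1$. Write $W_1=Bf=\rho+\phi$ as in \eqref{param}, where
\begin{equation}\label{feq}
f+\cE f=\tilde c\,\cN(W_1)+\mu\cdot Z+f_2.
\end{equation}
By \eqref{core} and \eqref{wbound},
\begin{equation}\label{fbound}
f=|Q|^2Q+O(\e^2L\nu),\qquad|f|\lesssim\e\nu.
\end{equation}
Lemma \ref{kernels} and \eqref{core} then give $|\phi-Q|+|(D-\xi_0)\phi|\lesssim L\nu$. Define $R=e^{-i\Phi(3Y)}\rho(3Y)$. For $x<0$, we have $|\rho|\lesssim\e^2e^{\e x/2}$. For $0\le x\le3Y$,
$$|\rho-Re^{i\Phi}|\lesssim\e\int_x^{3Y}\nu\lesssim\e^2e^{-\e x/2}+\e h^{2/3}.$$
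Since $D\rho=k_x\rho+r_xf$ and $k_x-k=O(h|x|)$, this proves (i) and (ii).

To bound $R$, we insert \eqref{fbound} in \eqref{param}. The phase $\xi_0x-\Phi(x)$ is not stationary, so one integration by parts shows that $|Q|^2Q$ contributes $O(\e^3)$. The rest contributes $O(\e^3L)$.

Now let $x\ge3Y$. There $\theta\lesssim h$ and $\nu\lesssim hc$. Since $\big||\rho|'\big|\lesssim|f|\lesssim\nu$, we have $K^\sharp*|\rho|\lesssim|\rho|+h$. Also $K_{1/\e}^\sharp*|f|\lesssim hL/\e\le h^{2/3}$, by \eqref{fbound}. Therefore \eqref{feq} and \eqref{error} give
$$\big||\rho|'\big|\lesssim|f|\lesssim hc\,(|\rho|+h^{2/3}).$$
As $\int_0^\infty hc\lesssim1$, Gronwall's inequality proves (iii) for $x\geq3Y$. For $x\le-3Y$ it is clear.

\emph{Step 4: continuity.} Take a convergent sequence of parameters. Along a subsequence, $\mu$ converges, $W_1$ converges locally uniformly, $f$ converges weak-$*$, and $W_2$ converges weakly in $\cH$. The kernels of $B$ and $\cE$ are continuous in the parameters and dominated, and $P^{-1}$ and its adjoint are strongly continuous. So the limit solves \eqref{inner} and \eqref{outer} in the limiting balls. Uniqueness gives (iv).
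\end{proof}

We compute the multipliers from the local conservation of mass and energy. Let $\chi=\chi_0(x/Y)$, where $\chi_0\in C_c^\infty(-2,2)$ is real and equals $1$ on $[-1,1]$. Set
$$I_1=\im\la c^{-1}\mu\cdot Z,\chi W\ra,\qquad I_2=\im\la c^{-1}\mu\cdot Z,\chi\Lambda W\ra.$$
These are continuous functions of $(\e,\xi_0)$, by (iv) and an integration by parts.

\begin{proposition}[Balance laws]\label{balance}
We have $|\mu|\lesssim\e^{-4}(|I_1|+|I_2|)$ and
\begin{equation}\label{I1}
I_1=(1-\sigma)vhM-\tfrac12\ell'(k)|R|^2+o(h\e+|R|^2).
\end{equation}
If $I_1\ge0$, then $|R|^2\lesssim h\e$, $\cN(W)=|W|^2W$ everywhere, and
\begin{equation}\label{I2}
I_2=(1-2\sigma)a(\xi_0)vhM-\tfrac12a(k)\ell'(k)|R|^2+o(h\e).
\end{equation}
\end{proposition}

\begin{proof}
We replace $W$ by $Q$, after moving $D-\xi_0$ onto the first factor in the second line below. This gives
\begin{align*}
I_1&=\mu_1\re\la Z_1,\zeta_1\ra+o(\e^3|\mu|),\\
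I_2-(\lambda+v\xi_0)I_1&=v\e\mu_2\re\la Z_2,\zeta_2\ra+o(\e^4|\mu|).
\end{align*}
As $\re\la Z_j,\zeta_j\ra\sim\e^3$, the bound for $\mu$ follows.

Next, we write \eqref{modified} as
\begin{equation}\label{divided}
c^{-1}\Lambda W-a(D)W-h\beta_h(D)W-\cN(W)=c^{-1}\mu\cdot Z.
\end{equation}
Let $\approx$ denote equality up to $o(h\e+|R|^2)$. Note that $h^{4/3}=o(h\e)$ and $hY=o(1)$. By Lemma \ref{symbol} and Proposition \ref{construction}, for $j=0,1$,
$$h\int\frac\chi c|W|^2\approx hM,\qquad h\la\beta_h(D)W,\chi\Lambda^jW\ra\approx-i(1-2\sigma)a(\xi_0)^jvhM.$$

The commutator $[\chi,a(D)]$ has kernel $(\chi(x)-\chi(x'))\check a(x-x')$. This kernel has total mass $O(1)$, and up to $O(e^{-Y/8})$ it lives where $\frac Y2\le|x|,|x'|\le3Y$. On the negative part of this set, $W=O(h^{2/3})$ in $C^1$. On the positive part, $\Phi=kx+O(h^{1/3})$, so
$$W=Re^{ikx}+O(h^{1/3}|R|+h^{2/3})\quad\text{in }C^1.$$
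The right edge of $\chi$ contributes $-z$ to $\int(\chi(x)-\chi(x-z))\,dx$. Moreover, $\int z\check a(z)e^{-ikz}dz=ia'(k)$ and $\lambda+vk=a(k)$. Hence, for $j=0,1$,
\begin{align*}
\la[\chi,a(D)]W,\Lambda^jW\ra&\approx-ia'(k)a(k)^j|R|^2,\\
\la[\chi,\Lambda]W,a(D)^jW\ra&\approx-iva(k)^j|R|^2.
\end{align*}

We pair \eqref{divided} with $\chi W$ and take the imaginary part. The nonlinear term drops out, and
\begin{align*}
\im\la c^{-1}\Lambda W,\chi W\ra&=\frac v2\int(\chi/c)'|W|^2\approx\sigma vhM-\frac v2|R|^2,\\
\im\la a(D)W,\chi W\ra&=\frac1{2i}\la[\chi,a(D)]W,W\ra\approx-\frac12a'(k)|R|^2.
\end{align*}
Since $\ell'=v-a'$, this proves \eqref{I1}.

If $I_1\ge0$, then \eqref{I1} gives $|R|^2\lesssim h\e$. By (ii) and (iii), $|W|^2\le\theta$ everywhere. We now pair \eqref{divided} with $\chi\Lambda W$. The first term is real. The nonlinear term contributes $\frac v4\int\chi'|W|^4\approx0$. Finally,
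\begin{align*}
2i\im\la a(D)W,\chi\Lambda W\ra&=\la[\chi,a(D)]W,\Lambda W\ra-\la[\chi,\Lambda]W,a(D)W\ra\\
&\approx ia(k)\ell'(k)|R|^2.
\end{align*}
This proves \eqref{I2}.
\end{proof}

\section{Nonexistence of Small Solitons}\label{s:no}

In this section there is no parameter $h$. We show that the soliton cannot avoid radiating.

\begin{proposition}[Nonexistence]\label{nosoliton}
If $\e_0$ is small, the equation $\ell(D)W=|W|^2W$ has no solution with
$$|W-Q|\le\e^{5/3}e^{-\e|x|/2},\qquad\re\la W-Q,Z_j\ra=0\quad(j=1,2).$$
\end{proposition}

Suppose that $W$ is such a solution. The Fourier transform of $|W|^2W$ must vanish at $k$. We will show that it is positive there.

\subsection{The equation in Fourier space}
First, $W$ equals $W^\dagger(x)=\overline{W(-x)}$. Indeed, $\check g_0+ir_0\one_{x>0}e^{ikx}$ is a fundamental solution of $\ell(D)$. Its convolution with $|W|^2W$ differs from $W$ by a multiple of $e^{ikx}$, and this multiple is zero because both functions decay at $-\infty$. The function $W^\dagger$ satisfies the same hypotheses as $W$, since $Q^\dagger=Q$ and $Z_j^\dagger=-Z_j$. By Lemma \ref{kernels}, $w=W-W^\dagger$ obeys $\|w-\cK w\|_\omega\lesssim\e^{2/3}\|w\|_\omega$. Lemma \ref{nondeg} gives $w=0$.

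Thus $W=\sqrt A\,e^{i\xi_0x}\int q(s)e^{isx}ds$ with $q$ real, and
\begin{equation}\label{qeq}
\tilde\ell q=F(q):=q*q*q^-,\qquad q^-(s)=q(-s).
\end{equation}
Here
$$\tilde\ell(s)=\ell(\xi_0+s)/A=\e^2+s^2+\alpha s^3+O(s^4).$$
The only real zero of $\tilde\ell$ is $-\kappa$, where $\kappa=\xi_0-k\sim1$. The soliton $Q$ corresponds to
$$q_0(s)=2^{-1/2}\sech(\gamma s),\qquad\gamma=\frac\pi{2\e}.$$
It satisfies $(\e^2+s^2)q_0=F(q_0)$ and $q_0*q_0=s/\sinh(\gamma s)$.

By the hypothesis, $q$ and $F(q)$ are analytic for $|\im s|\le\e/4$, where $|q|\lesssim1$ and $|F(q)|\lesssim\e^2$. Also $\|F(q)-F(q_0)\|_{L^\infty}\lesssim\e^{8/3}$ and $\|F(q)\|_{L^2}\lesssim\e^{5/2}$. We divide \eqref{qeq} by $\tilde\ell$, and use $|q|\lesssim1$ within distance $\e^2$ of $-\kappa$. This gives
\begin{equation}\label{L1}
\|q-q_0\|_{L^1}\lesssim\e^{5/3},\qquad\|q\|_{L^1}\lesssim\e.
\end{equation}

In these variables, $\cK$ becomes $\hat\cK\psi=(\e^2+s^2)^{-1}q_0*q_0*(2\psi+\psi^-)$. Put $\varkappa=\e+|s|$. We claim that $I-\hat\cK$ has a uniformly bounded inverse on the real-valued functions in $L^1$, and also on those with
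$$\|\psi\|_*=\sup|\psi|/(\varkappa^2q_0)<\infty.$$
By scaling, we may take $\e=1$. The kernel is trivial, because $\zeta_j^\dagger=-\zeta_j$. On $L^1$ the operator $\hat\cK$ is compact. For the other norm, we note that
$$\lim_{|s|\to\infty}\frac{3\,q_0*q_0*(\varkappa^2q_0)}{(1+s^2)\varkappa^2q_0}=6\int_0^1(1-t)t^2dt=\frac12.$$
So $\hat\cK$ is the sum of a compact operator and one of norm at most $\frac34$. The claim follows from the Fredholm alternative.

\subsection{Low and high frequencies}
Let $S_0<\kappa/2$ be a small constant, and let $\Pi=\one_{|s|\le S_0}$. We take $\e_0$ small in terms of $S_0$.

\begin{lemma}[Comparison function]\label{comparison}
There is a real function $\tilde q=q_0(1+O(\varkappa+\varkappa^2))$ such that $\tilde\ell\tilde q=F(\tilde q)$ for $|s|\le S_0$. The implicit constant does not depend on $S_0$.
\end{lemma}

\begin{proof}
For odd $\psi$, we have $F'(q_0)\psi=q_0*q_0*\psi$. Also $q_0*q_0*(sq_0)=\frac s3F(q_0)$ and $q_0*q_0*q_0'=\partial_sF(q_0)$. Therefore $q_1=-\frac\alpha2(3sq_0+\e^2q_0')$ satisfies
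$$(\e^2+s^2)q_1-F'(q_0)q_1=-\alpha s^3q_0,\qquad|q_1|\lesssim\varkappa q_0.$$
It suffices to find $\tilde q=q_0+q_1+\psi$ with
\begin{multline*}
(\e^2+s^2)(\psi-\hat\cK\psi)=\Pi\big[F(\tilde q)-F(q_0)-F'(q_0)(\tilde q-q_0)\\
-(\tilde\ell-\e^2-s^2)\tilde q+\alpha s^3q_0\big].
\end{multline*}
We have $(\varkappa^iq_0)*(\varkappa^jq_0)\lesssim\varkappa^{i+j+1}q_0$. So the right side is bounded by $C\varkappa^4q_0(1+S_0(1+\|\psi\|_*)^3)$. Its difference for two arguments of norm at most $n$ is bounded by $CS_0(1+n)^2\varkappa^4q_0\|\psi-\psi'\|_*$. For small $S_0$, the contraction principle applies on a fixed ball.
\end{proof}

\begin{lemma}[Tail bound]\label{tail}
Let $S_0/2\le S\le\kappa-\e$ and $N\ge1$. Suppose that $q_*$ is supported in $[-S,S]$, and that
$$|q_*(s)|\le\frac{Ne^{-\gamma|s|}}{\kappa-|s|},\qquad\|q_*\|_{L^1}\lesssim\e,\qquad\|q_*\|_{L^\infty}\lesssim1.$$
Then, with a constant depending on $S_0$,
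$$\int_{|s|>S}|q|\lesssim L^3N^3e^{-\gamma S}+\e L\int_{|s|\le S}|q-q_*|.$$
\end{lemma}

\begin{proof}
Write $F(q_*)(s)$ as an integral over $s_1+s_2+s_3=s$, and let $|s|\ge S-\e$. Where some $|s_j|\le2\kappa/3$, we bound that factor pointwise and integrate the other two. This gives $O(L^2N^3e^{-\gamma S})$. Elsewhere $\sum|s_j|\ge2\kappa$, and the contribution is smaller. Moreover, $F(q_*)$ is supported in $|s|\le3\kappa$, and
\begin{equation}\label{Fdiff}
\|F(q)-F(q_*)\|_{L^1\cap L^\infty}\lesssim\e\|q-q_*\|_{L^1}.
\end{equation}
So, on $|s|\ge S-\e$, the function $F(q)$ is bounded in $L^1\cap L^\infty$ by
$$\delta=C\big(L^2N^3e^{-\gamma S}+\e\|q-q_*\|_{L^1}\big).$$
As $|\tilde\ell|\gtrsim|s+\kappa|$ there, the part of the tail with $|s+\kappa|\ge\e^2$ is $O(L\delta)$.

On the disc $|s+\kappa|\le\e/4$, the function $F(q)$ is analytic and bounded by $1$. On the real diameter it is bounded by $\delta\ge e^{-\gamma\kappa}$. The two-constants theorem in each half-disc gives
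$$|F(q)|\le\min(1,\delta)^{1-C\e}\lesssim\delta\qquad\text{for }|s+\kappa|\le\e^2.$$
By the maximum principle, $|q|\lesssim\e^{-2}\delta$ on this smaller disc. Hence the whole tail is $O(L\delta)$. Since $\e L=o(1)$, we can absorb the part of $\|q-q_*\|_{L^1}$ coming from $|s|>S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nosoliton}]
\emph{Step 1: low frequencies.} Let $\psi=\Pi(q-\tilde q)$. We subtract the equations for $q$ and $\tilde q$. We have $(\e^2+s^2)/\tilde\ell=1+O(S_0)$ on $|s|\le S_0$, and $(1-\Pi)\hat\cK$ has norm $o(1)$ on $L^1$. With \eqref{L1}, this gives
$$\|\psi-\hat\cK\psi\|_{L^1}\le(CS_0+o(1))\|\psi\|_{L^1}+C\|(1-\Pi)(q-\tilde q)\|_{L^1}.$$
We now fix $S_0$ small, so that $\|\psi\|_{L^1}\lesssim\int_{|s|>S_0}|q|+e^{-\gamma S_0}$. Lemma \ref{tail} with $q_*=\Pi\tilde q$ then gives $\|q-\tilde q\|_{L^1}\lesssim L^3e^{-\gamma S_0}$. By the equations again, $|\psi|\lesssim\e^{-1}L^3e^{-\gamma S_0}$. Therefore
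\begin{equation}\label{start}
q(s)\sim e^{-\gamma|s|}\qquad\text{for }|s|\le S_0/2.
\end{equation}

\emph{Step 2: an upper bound.} For $S\le\kappa-\e$, let
$$q_S=q\one_{|s|\le S},\qquad N(S)=1+\sup_{|s|\le S}(\kappa-|s|)e^{\gamma|s|}|q(s)|.$$
For $S\ge S_0/2$, Lemma \ref{tail} with $q_*=q_S$ and \eqref{Fdiff} give
\begin{equation}\label{volterra}
\|F(q)-F(q_S)\|_{L^\infty}\lesssim\e L^3N(S)^3e^{-\gamma S}.
\end{equation}
We estimate $e^{\gamma S}|F(q_S)(s)|$ at $s=\pm S$. Where two of the $|s_j|$ exceed $2S/3$, we gain a factor $e^{-\gamma S/3}$, and the contribution is $O(\e N(S)^3)$. Elsewhere, say, $|s_2|,|s_3|\le2S/3$. Integration in $s_2$ then gives a multiple of
$$N(\tfrac23S)^2\int_{|s_1|\le S}N(|s_1|)\,\frac{\e+|s-s_1|}{\kappa-|s_1|}\,e^{-\gamma(|s_1|+|s-s_1|-S)}\,ds_1.$$
If $s_1$ has the sign of $s$, the fraction is at most one. If not, the exponential equals $e^{-2\gamma|s_1|}$, and its product with the fraction is bounded. Since $\tilde\ell(\pm S)\gtrsim\kappa-S$, we conclude that
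$$N(S)\le C+CN(\tfrac23S)^2\int_0^SN(S')\,dS'+C\e L^3N(S)^3.$$
As long as $\e L^3N(S)^3\le1$, Gronwall's inequality extends a bound for $N(S)$ to a bound for $N(\frac32S)$. We start from \eqref{start} and need a bounded number of steps. By continuity, $N(\kappa-\e)\lesssim1$.

\emph{Step 3: a lower bound.} Let $S_0/2\le S\le\kappa-\e$. Suppose that $q\ge0$ on $[-S,S]$ and $q\ge\eta e^{-\gamma|s|}$ on $[-\frac S2,\frac S2]$. In $F(q_S)(\pm S)$, keep only the region where all $s_j$ have the same sign and $|s_j|\le S/2$. This gives $F(q_S)(\pm S)\gtrsim\eta^3e^{-\gamma S}$.

For fixed $\eta$ and small $\e$, this dominates the error \eqref{volterra}. As $0<\tilde\ell(\pm S)\lesssim1$, we get $q(\pm S)\gtrsim\eta^3e^{-\gamma S}$. We start again from \eqref{start}. By continuity and a bounded number of doublings of $S$, we obtain $q\gtrsim e^{-\gamma|s|}$ for all $|s|\le\kappa-\e$.

Finally, take $S=\kappa-\e$ and evaluate at $s=-\kappa$. The same lower bound and \eqref{volterra} give $F(q)(-\kappa)\gtrsim e^{-\gamma\kappa}$. This contradicts \eqref{qeq}, since $\tilde\ell(-\kappa)=0$.
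\end{proof}

\section{Self-similar Profiles}

We now fix $\e_0$ small enough for all the results above. For $\beta\ge0$, let $[f]_\beta=\int_{\R^2}|\eta|^\beta|\hat f(\eta)|\,d\eta$, where $\hat f$ is normalized so that $\widehat{fg}=\hat f*\hat g$. Let $X_\beta$ be the algebra of functions with $\hat f\in L^1$ and norm $[f]_0+[f]_\beta$. By \eqref{group},
\begin{equation}\label{decay}
[S(\tau)f]_\beta=e^{-b(\sigma+\beta)\tau}[f]_\beta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{profile}]
\emph{Step 1: removing the multipliers.} Let $m$ be large. We study $I_1$ and $I_2$ on the rectangle $(\e,\xi_0)\in[h^{1/4},\e_0]\times J$.

On the side $\e=h^{1/4}$, we have $|R|^2\lesssim\e^6L^2=o(h\e)$. So $I_1>0$ by \eqref{I1}.

On the side $\e=\e_0$, we claim that $I_1<0$ for all small $h$. Otherwise $I_1\ge0$ along a sequence with $h\to0$ and $\xi_0$ convergent. By Proposition \ref{balance}, the truncation is inactive, and $|R|^2$, $I_1$, $I_2$ and $\mu$ tend to zero. By Proposition \ref{construction}, a subsequence of the functions $W$ converges locally uniformly. The limit solves $\ell(D)W=|W|^2W$, satisfies the orthogonality conditions, and obeys $|W-Q|\lesssim\e^2Le^{-\e|x|/2}$. This contradicts Proposition \ref{nosoliton}.

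At any point where $I_1=0$, \eqref{I1} and \eqref{I2} give
$$I_2=vhM\big(\mathcal B(\xi_0)+o(1)\big).$$
So $\pm I_2>0$ at the zeros of $I_1$ on the side $\xi_0=\xi_\pm$. Let $\xi_1$ be the midpoint of $J$. By compactness, for a large constant $C_h$, the function $I_2+C_h(\xi_0-\xi_1)|I_1|$ has the sign $\pm$ on the whole side $\xi_0=\xi_\pm$. The Poincar\'e--Miranda theorem now gives a point with $I_1=I_2=0$. There $\mu=0$ and $\cN(W)=|W|^2W$. Thus $W$ solves \eqref{1d}, and it is not zero because it is close to $Q$.

\emph{Step 2: regularity.} From now on, constants may depend on $m$. By \eqref{interior}, $W$ is smooth, and its derivatives are bounded on each half-line $x\ge x_0$. Hence $U=\cJ W$ is smooth for $y\ne0$ and has the stated bounds away from the origin. By Proposition \ref{construction}(i), $U$ is bounded, and $|y|^{-2}U$, $|y|^{-1}\nabla U$ and $\Delta U$ are square integrable near the origin. Approximating $W$ by its cutoffs, we get $\cA U=|U|^2U$ in the sense of distributions.

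Let $\chi_\delta$ be a smooth radial cutoff to $|y|\lesssim\delta$, and let $U_0=\chi_\delta U$. Then $[U_0]_0\lesssim\|U_0\|_{H^2}\to0$ as $\delta\to0$. The functions $U-U_0$ and $|U|^2U-|U_0|^2U_0$ are smooth symbols of negative order. By a dyadic decomposition, they belong to every $X_\beta$. In particular, $U\in X_0$. Duhamel's formula and \eqref{decay} give
$$U=i\int_0^\infty S(\tau)(|U|^2U)\,d\tau.$$
Consider the norm $\|f\|_{\beta,N}=\int\min(\la\eta\ra,N)^\beta|\hat f|\,d\eta$. Since $S(\tau)$ lowers frequencies, its norm here is at most $e^{-b\sigma\tau}$. Therefore
$$\|U_0\|_{\beta,N}\le C_\beta[U_0]_0^2\|U_0\|_{\beta,N}+C_{\beta,\delta},$$
with constants independent of $N$. We take $\delta$ small, and then let $N\to\infty$. Thus $U\in X_\beta$ for all $\beta$, and $U$ is smooth.
\end{proof}

\section{Blow-up}

\begin{proof}[Proof of Theorem \ref{blowup}]
We use the normalization \eqref{flow}. Choose $\beta$ with $b\beta\ge3[U]_0^2+1$, and regard $X=X_\beta$ as a real Banach space. Since $X$ is an algebra and $S(\tau)$ is a strongly continuous semigroup on it, \eqref{flow} is locally well-posed in $X$. Its time-one map $\Psi$ is smooth near the fixed point $U$.

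The linearized generator is $-i\cA+\mathcal U$, where $\mathcal Uw=i(2|U|^2w+U^2\bar w)$. Split $\mathcal U=\mathcal U_1+\mathcal U_2$ by restricting $\hat w$ to $|\eta|>N$ and to $|\eta|\le N$. The operator $\mathcal U_2$ is compact on $X$. Indeed, the translates of the Fourier transforms of $|U|^2$ and $U^2$ by $|\eta|\le N$ form a compact set in $L^1(\la\eta\ra^\beta d\eta)$. For large $N$, dominated convergence gives
$$[\mathcal U_1w]_0+[\mathcal U_1w]_\beta\le(3[U]_0^2+1)[w]_\beta.$$

By \eqref{decay} and Gronwall's inequality, the semigroup generated by $-i\cA+\mathcal U_1$ decays exponentially, first in $[\cdot]_\beta$ and then in $[\cdot]_0$. A compact perturbation of the generator changes a semigroup by compact operators \cite[Appendix C]{EN}. So $D\Psi(U)$ has essential spectral radius less than one.

Hence there exist $\varrho<1$ and an invariant splitting $X=X^s\oplus X^u$, with $\dim X^u<\infty$, such that the spectrum of $D\Psi(U)$ lies in $|z|<\varrho$ on $X^s$ and in $|z|>\varrho$ on $X^u$. We apply the strong stable manifold theorem for maps, which does not require $\Psi$ to be invertible \cite[Section 5]{HPS}. It gives a Lipschitz map $\Gamma$ from a neighborhood of $0$ in $X^s$ to $X^u$, with $\Gamma(0)=0$, such that
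$$\big\|\Psi^n(U+w+\Gamma(w))-U\big\|_X\lesssim\varrho^n.$$

This manifold contains test functions. Let $e_1,\dots,e_n$ be a basis of $X^u$, and let $\pi^s,\pi^u$ be the projections. Since $C_c^\infty$ is dense in $X$, we can choose $V_*,\tilde e_j\in C_c^\infty$ as close as we wish to $U,e_j$. Put $V_0=V_*+\sum t_j\tilde e_j$. The finite-dimensional equation
$$\pi^u(V_0-U)=\Gamma\big(\pi^s(V_0-U)\big)$$
has a small solution $(t_1,\dots,t_n)$ by the contraction principle. The solution $V(\tau)$ of \eqref{flow} with data $V_0\in C_c^\infty$ is then global, and it converges exponentially to $U$ in $X\subset L^\infty$.

By \eqref{simvar}, we obtain a solution $u$ of $(\textup{NLS}_\sigma)$ on $[0,\frac1{2\sigma b})$ with data $V_0$. It is bounded on compact subintervals. The estimate
\begin{equation}\label{tame}
\||u|^2u\|_{H^s}\lesssim\|u\|_{L^\infty}^2\|u\|_{H^s}
\end{equation}
and uniqueness in $X_0$ show that it is continuous in every $H^s$. Rescaling the blow-up time to $1$ finishes the proof.
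\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
For $\sigma<\frac12$, we apply Theorem \ref{blowup}. Let $\sigma>\frac12$, so that $\sigma>s_c$. By \cite[Theorem 1.1 and its proof]{HS}, data in $H^\sigma$ give a solution in $C_tH^\sigma\cap L_t^2L^\infty$, on an interval that depends only on $\|u_0\|_{H^\sigma}$. Higher regularity persists by \eqref{tame}. The mass and the energy bound the $H^\sigma$ norm, so the solution is global.
\end{proof}

\end{document}
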